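\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[3]

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\matn{M_{n}(\C)}
\def\Ree{\mathrm{Re}\,}
\def\Imm{\mathrm{Im}\,}
\def\cE{\mathcal{E}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp uniqueness with partial data in 2D]{Sharp global uniqueness for the
multi-channel Gel'fand-Calder\'on problem with partial data in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Cauchy data on an arbitrary boundary arc of a smooth planar domain
determine $v$ in the equation $-\Delta\psi+v\psi=0$, where $v$ is any matrix-valued
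measure with relative form bound less than $1$. This covers all potentials in
$L\log L$. The constant $1$ is optimal: there are distinct real potentials with
relative form bound $1$, lying in $L(\log L)^\alpha$ for every $\alpha<1$, which have
the same Dirichlet-to-Neumann map on the whole boundary. In particular, uniqueness
fails in $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

Consider the Schr\"odinger equation
\begin{equation}\label{equa}
-\Delta\psi+v\psi=0\quad\text{on }D\subset\R^2,
\end{equation}
where $\psi$ has $n\ge1$ components, or channels, and $v$ takes values in the space
$\matn$ of complex $n\times n$ matrices. The Gel'fand-Calder\'on problem asks whether
boundary measurements of the solutions determine $v$. Santacesaria \cite{S} proved a
stability estimate for this problem, for $C^2$ potentials and measurements on the whole
boundary.

Here we answer a different question: how singular can $v$ be before uniqueness is lost?
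We find the threshold, and we show that it is the same for the whole boundary and for an
arbitrarily small arc.\smallskip

Let $D$ be a bounded connected open set with $C^\infty$ boundary. A potential is a finite
$\matn$-valued Borel measure $v$ on $D$, and $|v|$ is its total variation for the
operator norm. The \emph{relative form bound} $\beta(v)$ is the infimum of the numbers
$a>0$ for which there is $b$ such that
\begin{equation}\label{formbound}
\int_D|u|^2\,d|v|\le a\int_D|\nabla u|^2\,dx+b\int_D|u|^2\,dx,
\qquad u\in C^\infty(\bar D).
\end{equation}
If $\beta(v)<\infty$, each $u\in H^1(D)$ defines by density an element of $L^2(|v|)$, and
\[
\cE_v(\psi,\phi)=\sum_{i=1}^2\int_D{}^t(\partial_i\phi)\,\partial_i\psi\,dx
+\int_D{}^t\phi\,dv\,\psi
\]
is a bounded bilinear form on $H^1(D,\C^n)$; here ${}^t$ denotes transposition. A solution
of \eqref{equa} is a $\psi\in H^1(D,\C^n)$ with $\cE_v(\psi,\phi)=0$ for all
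$\phi\in H^1_0(D,\C^n)$.

Let $\Gamma\subset\partial D$ be open and non-empty. Let $H^1_\Gamma$ consist of the
functions in $H^1(D,\C^n)$ whose boundary value has compact support in $\Gamma$. The
Cauchy data on $\Gamma$ are
\[
\cC_\Gamma(v)=\left\{\left(\psi|_{\partial D},\,\partial_\nu\psi|_\Gamma\right):
\psi\in H^1_\Gamma\text{ solves \eqref{equa}}\right\},
\]
where $\partial_\nu\psi|_\Gamma$ is the functional $\cE_v(\psi,\cdot)$ on $H^1_\Gamma$.
When the Dirichlet problem is uniquely solvable, $\cC_\Gamma(v)$ is the graph of the
partial Dirichlet-to-Neumann map. The inverse problem is to recover $v$ from
$\cC_\Gamma(v)$.\smallskip

For $\Gamma=\partial D$ and $n=1$, global uniqueness is due to Bukhgeim \cite{B}. It was
established for $v\in L^p$ with $p>2$ in \cite{BIY} and with $p>4/3$ in \cite{BTW}. The
range $p>1$ was reached recently by C\^arstea and Wang \cite{CW}; see also Feizmohammadi
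\cite{F}. Matrix-valued $C^1$ potentials were treated in \cite{NS2}. For arbitrary
$\Gamma$, uniqueness for regular potentials was proved by Imanuvilov, Uhlmann and Yamamoto
\cite{IUY}, and was extended to Riemann surfaces in \cite{GT} and to systems in \cite{IY2}.
The weakest published hypothesis for arbitrary $\Gamma$ that we know of is
$v\in W^{1,p}$, $p>2$ \cite{IY1}. Potentials coming from real conductivities have a
separate theory, for which we refer to \cite{AP}, \cite{NRT}.

We prove the following two theorems.

\begin{theo}\label{theo1}
Let $D\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary, and let
$\Gamma\subset\partial D$ be open and non-empty. Let $v_1,v_2$ be $\matn$-valued measures
on $D$ with $\beta(v_1)<1$ and $\beta(v_2)<1$. If $\cC_\Gamma(v_1)=\cC_\Gamma(v_2)$, then
$v_1=v_2$.
\end{theo}

\begin{theo}\label{theo2}
Let $D$ be as above and let $K\subset D$ be a closed disc. There is a function $v\le0$,
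smooth outside $\partial K$ and vanishing on $K$ and near $\partial D$, with the following
properties.
\begin{itemize}
\item[\it i)] $\beta(v)=1$, and $\int_D|v|\log^\alpha(2+|v|)\,dx<\infty$ for all
$0\le\alpha<1$.
\item[\it ii)] Let $v_0\in L^\infty(D,\matn)$ vanish outside $K$. Then equation
\eqref{equa} with the potential $vI+v_0$, where $I$ is the identity matrix, has exactly
one solution for each boundary value in $H^{1/2}(\partial D,\C^n)$.
\item[\it iii)] This solution vanishes on $K$ and does not depend on $v_0$. Hence all the
potentials $vI+v_0$ have the same Dirichlet-to-Neumann map on $\partial D$.
\end{itemize}
\end{theo}

The hypothesis of Theorem \ref{theo1} does not restrict the size of the potentials.
Trudinger's inequality \cite{Tr} and the duality of $L\log L$ and $\exp L$ give
$\int_D|v||u|^2dx\le C\|v\|_{L\log L}\|u\|_{H^1}^2$. Bounded functions are dense in
$L\log L$, so $\beta(v)=0$ for every $v\in L\log L$. One also has $\beta(v)=0$ for measures
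in the Kato class (see \cite{BEKS}), for instance when
$|v|(B(x,r))\le Cr^\varepsilon$ for some $\varepsilon>0$. This includes
$\delta$-interactions on curves and on fractal sets.

Thus, for every $\Gamma$ and every $n$, uniqueness holds in $L(\log L)^\alpha$ exactly when
$\alpha\ge1$, and in $L^p$ exactly when $p>1$. To our knowledge both theorems are new even
for $n=1$ and $\Gamma=\partial D$.\smallskip

The proof of Theorem \ref{theo1} starts from the scheme of \cite{S}, which builds on
\cite{A}, \cite{B}, \cite{NS}, \cite{NS2}. A matrix form of Alessandrini's identity, in
which one solution belongs to the transposed potential, is tested on Bukhgeim-type
solutions given by Neumann series. In \cite{S} the phase is $\lambda(z-z_0)^2$, the leading
term is evaluated by stationary phase, and the other terms are shown to be smaller.

The new step replaces this comparison of sizes. As a function of the phase, each term is
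the Fourier transform of a finite measure. The leading measure is a copy of $v_1-v_2$ placed
on a surface; for quadratic phases this surface is the complex parabola $\{(z,z^2)\}$. The
other measures give no mass to that surface. The identity forces a suitable sum of all
these measures to be absolutely continuous, so the leading one must vanish.

Several ingredients come from elsewhere. Phases that are real on the inaccessible boundary
were introduced in \cite{IUY}, and the Riemann-Roch theorem is used to find phases in
\cite{GT}. Reflection and doubling appear in \cite{Is}, \cite{Tz}. Neumann series of this
kind are studied term by term in \cite{Br}, \cite{BTW}.

Theorem \ref{theo2} is proved in section \ref{secopt}. It was suggested by the failure of
unique continuation for $L^1$ potentials \cite{KN}, \cite{KT}. Shielding by non-integrable
potentials, in higher dimensions, is due to \cite{GLU}. Our shield is made of narrow
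resonant wells, like those which approximate point interactions \cite{AGHH}, and we control
it by an Agmon estimate \cite{Ag}.

\section{Preliminaries}\label{secprel}

In sections \ref{secprel}--\ref{seclem} the potentials $v_1,v_2$ satisfy
$\beta(v_j)<1$. Constants $C$ may depend on $D,\Gamma,v_1,v_2$, but not on the phase $\Phi$
introduced below.\smallskip

Push a small arc, compactly contained in $\Gamma$, outwards. This gives a smooth domain
$\tilde D\supset D$ such that $\partial D\setminus\partial\tilde D$ has compact closure in
$\Gamma$, and a point $p\in\partial\tilde D\setminus\bar D$. Let $X$ be the Schottky double
of $\tilde D$. It is a compact connected Riemann surface which contains $\tilde D$, and it
has an anticonformal involution $z\mapsto z^*$ with fixed set $\partial\tilde D$. Put
$Y=X\setminus\{p\}$ and $u^*(z)=u(z^*)$.

Fix a smooth conformal metric on $X$, with distance $\varrho$, Laplacian $\Delta$ and area
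element $d\eta$. The Dirichlet integral is conformally invariant. Therefore the weak form of
\eqref{equa} does not depend on this metric.

Extend $v_j$ by zero to $\tilde D$ and then evenly to $X$, keeping the same letter. Put
\[
m_j=|v_j|,\qquad m=m_1+m_2,\qquad \sigma=v_1-v_2 .
\]
These measures are carried by $D\cup D^*$, so they give no mass to $\partial\tilde D$.
Choose numbers $a_0,a$ with $\max_j\beta(v_j)<a_0<a<1$. Applying \eqref{formbound} to $u$
and to $u^*$, we find $b>0$ such that
\begin{equation}\label{formX}
\int_X|u|^2\,dm_j\le a_0\left(\|\nabla u\|_{L^2(X)}^2+b\|u\|_{L^2(X)}^2\right),
\qquad u\in C^\infty(X).
\end{equation}
Let $R(z,\zeta)$ be the kernel of $(b-\Delta)^{-1}$ on $X$. It is positive, it is smooth off
the diagonal, and
\begin{equation}\label{Rlog}
R(z,\zeta)=\frac1{2\pi}\log\frac1{\varrho(z,\zeta)}+O(1).
\end{equation}

\begin{lem}\label{lem1}
The measure $m$ has no atoms. The integral operator with kernel $R$ has norm at most $a_0$
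on $L^2(m_j)$, and at most $2a_0$ on $L^2(m)$.
\end{lem}

We now choose the phases. Let $\mathfrak g$ be the genus of $X$ and fix
$q\in\partial\tilde D\setminus\{p\}$. Let $\cF$ be the real vector space of holomorphic
functions $F$ on $Y$ which have at most a pole of order $2\mathfrak g+1$ at $p$ and satisfy
\[
F(z^*)=\overline{F(z)},\qquad F(q)=0 .
\]
Let $E$ be the real linear span of the functions $F,F^2,F^3$ with $F\in\cF$. This space has
finite dimension, and we fix a Euclidean norm $|\Phi|$ on it. If $D$ is simply connected,
$E$ is the space of real cubic polynomials without constant term, in a suitable coordinate.

Define a map $\iota$ from $Y$ to the dual space $E'$, and a set $S\subset E'$, by
\[
\langle\Phi,\iota(z)\rangle=\Imm\Phi(z),\qquad S=\iota(Y)\setminus\{0\}.
\]
The set $S$ is $\sigma$-compact. For $\Phi\in E$ put
\[
e_\Phi(z)=e^{\Phi(z)-\overline{\Phi(z)}}=e^{2i\langle\Phi,\iota(z)\rangle}.
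\]

\begin{lem}\label{lem2}
\begin{itemize}
\item[\it i)] $\iota(z^*)=-\iota(z)$. The map $\iota$ vanishes exactly on
$Y\cap\partial\tilde D$ and is injective on $Y\setminus\partial\tilde D$.
\item[\it ii)] The set $S$ has Lebesgue measure zero in $E'$.
\item[\it iii)] If $c\in E'$ and $c\neq0$, then $\{\eta\in Y:c+\iota(\eta)\in S\}$ has zero
area.
\end{itemize}
\end{lem}

Next we define the Green function. By a theorem of Behnke and Stein \cite{BS}, the
non-compact Riemann surface $Y$ has a Cauchy kernel $k(z,\eta)$. It is a function in $z$ and
the coefficient of a $(1,0)$-form in $\eta$. It is holomorphic off the diagonal of
$Y\times Y$, and in each local coordinate $k(z,\eta)-(z-\eta)^{-1}$ is holomorphic across the
diagonal.

Let $\Omega=\Omega^*$ be a relatively compact open subset of $Y$ containing $\bar D$. Choose
$\chi\in C_c^\infty(Y)$ with $0\le\chi\le1$ and $\chi=1$ on $\Omega$. For $z,\zeta\in\Omega$
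set
\begin{align}
A(z,\zeta,\eta)\,d\eta&=-\frac{\chi(\eta)}{4\pi^2}\,k(z,\eta)\,\overline{k(\zeta,\eta)}
\;d\Ree\eta\;d\Imm\eta,\label{defA}\\
g_\Phi(z,\zeta)&=\int_YA(z,\zeta,\eta)\,\frac{e_\Phi(\zeta)}{e_\Phi(\eta)}\,d\eta .
\label{defg}
\end{align}
The right side of \eqref{defA} does not depend on the coordinate $\eta$. In the plane, with
$k=(z-\eta)^{-1}$, $\chi=1_D$ and $\Phi=\lambda(z-z_0)^2$, formula \eqref{defg} gives the
Green function of \cite{NS}, \cite{S}.

Let $\theta$ be smooth, with $0\le\theta\le1$, $\theta=1$ on $[0,1/2]$ and $\theta=0$ on
$[1,\infty)$. For small $r>0$ write $A=A^0+A^1$, where
\[
A^0(z,\zeta,\eta)=\theta\big(\varrho(z,\eta)/r\big)\,\theta\big(\varrho(\zeta,\eta)/r\big)\,
A(z,\zeta,\eta).
\]
Let $g_\Phi=g^0_\Phi+g^1_\Phi$ be the corresponding splitting of \eqref{defg}.

\begin{lem}\label{lem3}
There are $r,\kappa,C>0$ such that, for $z,\zeta\in\Omega$ and $|\Phi|\ge1$,
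\begin{align}
\int_Y|A^0(z,\zeta,\eta)|\,d\eta&\le\frac a{a_0}R(z,\zeta),\label{near}\\
\int_Y|A^1(z,\zeta,\eta)|\,d\eta&\le C,\label{far1}\\
|g^1_\Phi(z,\zeta)|&\le C|\Phi|^{-\kappa}.\label{far2}
\end{align}
\end{lem}

We fix this $r$. For matrix-valued functions $f$ define
\[
T_1f(z)=\int g_\Phi(z,\zeta)\,dv_1(\zeta)f(\zeta),\qquad
T_2f(z)=\int\overline{g_{-\Phi}(z,\zeta)}\;d\,{}^tv_2(\zeta)f(\zeta).
\]
The kernel $\overline{g_{-\Phi}}$ is given by \eqref{defg} with $A$ replaced by $\bar A$ and
with the same oscillating factor. Split $T_j=T_j^0+T_j^1$ as above. In $L^2$ spaces of
matrix-valued functions we use the operator norm pointwise. Since $m_j\le m$ are finite
measures, Lemmata \ref{lem1} and \ref{lem3} give
\begin{equation}\label{opnorms}
\begin{gathered}
\|T_j^0\|_{L^2(m_j)\to L^2(m_j)}\le a,\qquad
\|T_j^0\|_{L^2(m_j)\to L^2(m)}\le2a,\\
\|T_j^1\|_{L^2(m_j)\to L^2(m)}\le C|\Phi|^{-\kappa}.
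\end{gathered}
\end{equation}
Suppose that in the definition of $T_j^i$ we replace the integrand in $\eta$ by its absolute
value and the potential by $m_j$. Then the first two bounds remain true, and the third holds
with $C$ in place of $C|\Phi|^{-\kappa}$.

\begin{lem}\label{lem4}
For all sufficiently large $|\Phi|$ the series
\begin{equation}\label{series}
\mu_j=\sum_{k=0}^\infty(T_j)^kI,\qquad j=1,2,
\end{equation}
converge in $L^2(m)$. There are $\psi_1,\psi_2\in H^1_{\rm loc}(\Omega,\matn)$ such that
\[
-\Delta\psi_1+v_1\psi_1=0,\qquad-\Delta\psi_2+{}^tv_2\psi_2=0\quad\text{on }\Omega,
\]
and such that $\psi_1=e^\Phi\mu_1$ and $\psi_2=e^{-\bar\Phi}\mu_2$ as elements of $L^2(m)$.
\end{lem}

Lemmata \ref{lem1}--\ref{lem4} are proved in section \ref{seclem}.

\section{Proof of Theorem \ref{theo1}}

We first adapt the matrix identity of \cite{S} to measures and to partial data.

\begin{lem}\label{lemid}
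Assume that $\cC_\Gamma(v_1)=\cC_\Gamma(v_2)$. Then, for all sufficiently large $|\Phi|$,
\begin{equation}\label{ident}
\int_X\left(e_\Phi(z)\,{}^t\mu_2(z)-{}^t\mu_2(z^*)\right)d\sigma(z)\,\mu_1(z)=0 .
\end{equation}
\end{lem}

\begin{proof}
Let $u_1,u_2\in H^1_\Gamma$ be solutions on $D$ for the potentials $v_1$ and ${}^tv_2$,
respectively. By assumption there is a solution $\tilde u$ for $v_2$ with the same Cauchy
data as $u_1$. Thus $\cE_{v_1}(u_1,u_2)=\cE_{v_2}(\tilde u,u_2)$. Since
$\tilde u-u_1\in H^1_0$, we also have
\[
\cE_{v_2}(\tilde u-u_1,u_2)=\cE_{{}^tv_2}(u_2,\tilde u-u_1)=0 .
\]
It follows that
\begin{equation}\label{aless}
\int_D{}^tu_2\,d\sigma\,u_1=0 .
\end{equation}

The extended potentials are even, so $\psi_j^*$ solves the same equation as $\psi_j$. The
difference $\psi_j-\psi_j^*$ is odd and has zero trace on $\Omega\cap\partial\tilde D$. Its
columns, restricted to $D$, therefore belong to $H^1_\Gamma$. Hence \eqref{aless} holds for
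$u_j=\psi_j-\psi_j^*$. Substituting $z\mapsto z^*$ in the term containing $\psi_1^*$, we get
\[
\int_X{}^t(\psi_2-\psi_2^*)\,d\sigma\,\psi_1=0 .
\]
Finally $\overline{\Phi(z^*)}=\Phi(z)$, so $\psi_2^*=e^{-\Phi}\mu_2^*$. This gives
\eqref{ident}.
\end{proof}

Insert the series \eqref{series} into \eqref{ident} and split each factor $T_j$ as
$T_j^0+T_j^1$. A resulting term $\tau$ is specified by the following data:
\begin{itemize}
\item a number $\epsilon$, equal to $1$ for the first summand in \eqref{ident} and to $0$
for the second;
\item the numbers of factors $T_1$ and $T_2$, whose sum we call $N$;
\item the positions of the factors with superscript $1$, whose number we call $l$.
\end{itemize}
There are $2(N+1)\binom Nl$ terms with given $N$ and $l$. Let $I_\tau(\Phi)$ be the value of
the term $\tau$, with its sign. The reflection is an isometry of $L^2(m)$, and
$|\sigma|\le m$. By \eqref{opnorms} and the Cauchy-Schwarz inequality,
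\begin{equation}\label{bound1}
|I_\tau(\Phi)|\le C\,a^{N-l}\left(C|\Phi|^{-\kappa}\right)^l .
\end{equation}
For large $|\Phi|$ these bounds are summable over $\tau$, and \eqref{ident} becomes
$\sum_\tau I_\tau(\Phi)=0$.

Now write out each Green function by means of \eqref{defg}. For example, with $\zeta_0=z$,
\[
T_1^{i_1}\cdots T_1^{i_k}I\,(z)=\int\prod_{h=1}^k\left(A^{i_h}(\zeta_{h-1},\zeta_h,\eta_h)
\frac{e_\Phi(\zeta_h)}{e_\Phi(\eta_h)}\,d\eta_h\right)dv_1(\zeta_1)\cdots dv_1(\zeta_k).
\]
The factors $T_2$ give a similar chain, which starts at $z$ or at $z^*$. So $I_\tau(\Phi)$ is
an integral in the variables $z,\zeta_1,\dots,\zeta_N,\eta_1,\dots,\eta_N$. Its integrand
depends on $\Phi$ only through the factor $e^{2i\langle\Phi,w\rangle}$, where
\begin{equation}\label{defw}
w=\epsilon\,\iota(z)+\sum_{h=1}^N\big(\iota(\zeta_h)-\iota(\eta_h)\big)\in E'.
\end{equation}
The remaining factors define a matrix-valued measure which is independent of $\Phi$. This
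measure is absolutely continuous with respect to
\begin{equation}\label{product}
dm(z)\prod_{h=1}^Ndm(\zeta_h)\,d\eta_h .
\end{equation}
By the remark following \eqref{opnorms}, its total variation is at most $Ca^{N-l}C^l$. Let
$M_\tau$ be its image under the map $w$. Then
\begin{equation}\label{bound2}
I_\tau(\Phi)=\int_{E'}e^{2i\langle\Phi,w\rangle}\,dM_\tau(w),\qquad
\|M_\tau\|\le C\,a^{N-l}C^l .
\end{equation}

Fix an integer $s$ with $\kappa s>\dim E$ and put
\[
M=\sum_{\tau:\;l<s}M_\tau .
\]
This series converges in total variation. Indeed, the number of its terms with a given $N$
grows polynomially in $N$, and $a<1$.\smallskip

We claim that $M$ is absolutely continuous. Put $t=C|\Phi|^{-\kappa}$ and $t_0=(1-a)/2$. Let
$|\Phi|$ be so large that $t\le t_0$ and Lemma \ref{lemid} applies. By \eqref{bound1},
\begin{align*}
\left|\int_{E'}e^{2i\langle\Phi,w\rangle}dM(w)\right|
&=\Big|\sum_{\tau:\;l\ge s}I_\tau(\Phi)\Big|
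\le C\sum_N(N+1)\sum_{l\ge s}\binom Nl a^{N-l}t^l\\
&\le C\left(\frac t{t_0}\right)^s\sum_N(N+1)(a+t_0)^N\le C|\Phi|^{-\kappa s}.
\end{align*}
The Fourier transform of $M$ is also bounded, so it is integrable on $E$. Therefore $M$ has a
continuous density. By Lemma \ref{lem2} ii), the restriction of $M$ to $S$ is zero.\smallskip

We now compute this restriction in another way. Let $N\ge1$. By Lemma \ref{lem2} i), formula
\eqref{defw} can be written as
\[
w=c+\iota(\eta_1^*),\qquad c=\iota(\zeta_1)+c',
\]
where $c'$ depends neither on $\eta_1$ nor on $\zeta_1$. Each non-empty fibre of $\iota$ is a
single point or is contained in $\partial\tilde D$, so it is $m$-null by Lemma \ref{lem1}.
Integrating first in $\zeta_1$, we see that $\{c=0\}$ is a null set for the measure
\eqref{product}. Integrating first in $\eta_1$ and using Lemma \ref{lem2} iii), we see that
$\{c\ne0,\ w\in S\}$ is a null set too. Hence $M_\tau$ restricts to zero on $S$ whenever
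$N\ge1$.

The term with $N=0$, $\epsilon=0$ is a point mass at $0\notin S$. The term with $N=0$,
$\epsilon=1$ is the image measure $\iota_*\sigma$, and it is carried by $S$. We conclude that
\[
\iota_*\sigma=M|_S=0 .
\]
For a compact set $Z\subset D$ we have $\iota^{-1}(\iota(Z))=Z$, by Lemma \ref{lem2} i). Thus
$\sigma(Z)=(\iota_*\sigma)(\iota(Z))=0$. It follows that $v_1=v_2$, and Theorem \ref{theo1}
is proved. \qed

\section{Proofs of Lemmata \ref{lem1}, \ref{lem2}, \ref{lem3}, \ref{lem4}}\label{seclem}

\begin{proof}[Proof of Lemma \ref{lem1}]
On a surface there are smooth functions equal to $1$ at a given point and of arbitrarily
small $H^1$ norm. So \eqref{formX} excludes atoms.

Put $H=b-\Delta$. By duality, \eqref{formX} gives
\begin{equation}\label{dual}
\|H^{-1/2}(fm_j)\|_{L^2(X)}^2\le a_0\|f\|^2_{L^2(m_j)} .
\end{equation}
Let $R_\varepsilon$ be the kernel of
$H^{-1}e^{-\varepsilon H}=\int_\varepsilon^\infty e^{-tH}dt$. It is smooth, and it increases
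to $R$ as $\varepsilon\downarrow0$ because the heat kernel is positive. For $f,f'\ge0$,
\eqref{dual} yields
\[
\iint R_\varepsilon(z,\zeta)f(z)f'(\zeta)\,dm_j(z)\,dm_j(\zeta)
\le a_0\|f\|_{L^2(m_j)}\|f'\|_{L^2(m_j)} .
\]
Monotone convergence gives the first bound. The measure $m$ satisfies \eqref{formX} with
$2a_0$ in place of $a_0$, which gives the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
By the Riemann-Roch theorem, a divisor of degree $d\ge2\mathfrak g-1$ has a space of sections
of dimension $d-\mathfrak g+1$. Consequently the holomorphic functions on $Y$ with at most a
pole of order $2\mathfrak g+1$ at $p$ separate the points of $Y$. This space is invariant
under $f\mapsto\overline{f^*}$. Each of its elements is therefore of the form
$F_1+iF_2+\mathrm{const}$ with $F_1,F_2\in\cF$. So $\cF$ separates the points of $Y$.

i) The identity $\iota(z^*)=-\iota(z)$ follows from $\Phi(z^*)=\overline{\Phi(z)}$. It shows
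that $\iota$ vanishes at the fixed points of the involution. Let $z\ne z^*$. Since $\cF$
separates $z$ and $z^*$, the subspace $\{F\in\cF:F(z)\in\R\}$ is proper. In particular
$\iota(z)\neq0$.

Suppose that $\iota(z')=\iota(z)$, and take $F$ outside that subspace. Then
$\Imm F(z')=\Imm F(z)\ne0$ and $\Imm F(z')^2=\Imm F(z)^2$, so $F(z')=F(z)$. Such functions
span $\cF$. Hence $z'=z$.

ii) If $F\in\cF$ is non-zero, then $F,F^2,F^3$ are linearly independent. So $\dim E'\ge3$,
while $S$ lies in the smooth image of a surface.

iii) For $\xi=x+iy$ we have
$(\Imm\xi,\Imm\xi^2,\Imm\xi^3)=(y,\,2xy,\,3x^2y-y^3)$. The polynomial
\[
\Pi(t_1,t_2,t_3)=4t_1t_3-3t_2^2+4t_1^4
\]
vanishes at all these points. Suppose that $c+\iota(\eta)\in S$ on a set of positive area.
Take a non-zero $F\in\cF$ and put $c_h=\langle F^h,c\rangle$ for $h=1,2,3$. The function $F$
is holomorphic and non-constant, so it maps this set onto a set of positive area. There the
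polynomial
\[
\Pi\left(c_1+y,\;c_2+2xy,\;c_3+3x^2y-y^3\right)
\]
is zero, and thus it vanishes identically. Its coefficients of $x^2y$, $xy$ and $y$ are
$12c_1$, $-12c_2$ and $4c_3+16c_1^3$. Hence $c_1=c_2=c_3=0$. The functions $F^h$ span $E$, so
$c=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem3}]
The function $A^0$ vanishes unless $\eta$ is within distance $r$ of both $z$ and $\zeta$. For
small $r$ the three points then lie in one of finitely many fixed charts. In that chart
\[
|k(z,\eta)|\le\frac{1+Cr}{|z-\eta|},\qquad|k(\zeta,\eta)|\le\frac{1+Cr}{|\zeta-\eta|}.
\]
In the plane, for $|z-\zeta|\le1/2$,
\[
\frac1{4\pi^2}\int_{|\eta-z|<1}\frac{d\Ree\eta\;d\Imm\eta}{|z-\eta|\,|\zeta-\eta|}
=\frac1{2\pi}\log\frac1{|z-\zeta|}+O(1).
\]
By \eqref{Rlog} it follows that
\[
\int_Y|A^0|\,d\eta\le(1+Cr)^2\big(R(z,\zeta)+C\big),
\]
with $C$ independent of $r$. The left side vanishes unless $\varrho(z,\zeta)\le2r$. On that
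set $R$ tends to infinity uniformly as $r\to0$. Since $a>a_0$, \eqref{near} holds for small
$r$. We fix such an $r$.

On the support of $A^1$, one of $\varrho(z,\eta)$ and $\varrho(\zeta,\eta)$ is at least
$r/2$. With $\varrho_0=\min(\varrho(z,\eta),\varrho(\zeta,\eta))$ we therefore have
\begin{equation}\label{A1}
|A^1|\le C\varrho_0^{-1},\qquad|\nabla_\eta A^1|\le C\varrho_0^{-2}.
\end{equation}
This proves \eqref{far1}.

For \eqref{far2}, write $\Phi=\lambda\Phi_0$ with $\lambda\ge1$ and $|\Phi_0|=1$. The function
$\Phi_0$ is not constant. Its differential has only one pole, whose order is bounded
independently of $\Phi_0$. So $d\Phi_0$ has at most $\nu$ zeros counted with multiplicity,
for a fixed $\nu$. We claim that there is $c>0$, independent of $\Phi_0$ and of
$0<\varepsilon\le1$, such that
\begin{equation}\label{lower}
|d\Phi_0(\eta)|\ge c\,\varepsilon^\nu
\end{equation}
whenever $\eta\in\operatorname{supp}\chi$ has distance at least $\varepsilon$ from these
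zeros.

If not, there are $\Phi_h\to\Phi_\infty$ in the unit sphere of $E$, points
$\eta_h\to\eta_\infty$ and numbers $\varepsilon_h$ for which \eqref{lower} fails with
$c=1/h$. Take a coordinate disc around $\eta_\infty$ whose boundary contains no zero of
$\Phi_\infty'$. In this disc $\Phi_h'$ is the product of a monic polynomial of degree at most
$\nu$, which carries its zeros, and a zero-free function. The modulus of the second factor is
bounded below on the boundary of the disc, uniformly for large $h$. By the minimum principle
it is bounded below inside as well. This gives \eqref{lower} at $\eta_h$ with a fixed $c$,
which is a contradiction.

Let $Z$ consist of $z$, $\zeta$ and the zeros of $d\Phi_0$. Choose a smooth function
$0\le\chi_\varepsilon\le1$ which vanishes within distance $\varepsilon$ of $Z$, equals $1$ at
distance at least $2\varepsilon$ from $Z$, and satisfies
$|\nabla\chi_\varepsilon|\le C/\varepsilon$. By \eqref{A1},
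\[
\int_Y(1-\chi_\varepsilon)|A^1|\,d\eta\le C\varepsilon .
\]
Put $\varphi=2\Imm\Phi_0$. Integration by parts, \eqref{A1} and \eqref{lower} give
\[
\left|\int_Y\chi_\varepsilon A^1e^{-i\lambda\varphi}\,d\eta\right|
\le\frac1\lambda\int_Y\left|\operatorname{div}
\frac{\chi_\varepsilon A^1\nabla\varphi}{|\nabla\varphi|^2}\right|d\eta
\le\frac C{\lambda\,\varepsilon^{2\nu+2}} .
\]
Taking $\varepsilon=\lambda^{-\kappa}$ with $\kappa=1/(2\nu+3)$, we obtain \eqref{far2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem4}]
By \eqref{opnorms}, $T_j$ is a strict contraction of $L^2(m_j)$ for large $|\Phi|$, and it
maps $L^2(m_j)$ boundedly into $L^2(m)$. So \eqref{series} converges in $L^2(m)$, and
$\mu_j=I+T_j\mu_j$.

Put $G(z,\zeta)=e^{\Phi(z)}g_\Phi(z,\zeta)e^{-\Phi(\zeta)}$. This kernel is continuous off
the diagonal, and for fixed $\Phi$ it is bounded by a multiple of $R$. In a local coordinate
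$\partial_{\bar z}k(z,\eta)=\pi\delta(z-\eta)$. Hence, for $z,\zeta\in\Omega$,
\[
\partial_{\bar z}G(z,\zeta)=-\frac1{4\pi}\,e^{\overline{\Phi(z)}-\overline{\Phi(\zeta)}}\;
\overline{k(\zeta,z)},\qquad
4\,\partial_z\partial_{\bar z}G(z,\zeta)=\delta(z-\zeta).
\]
Define
\begin{equation}\label{defpsi}
\psi_1(z)=e^{\Phi(z)}I+\int G(z,\zeta)\,dv_1(\zeta)\,e^{\Phi(\zeta)}\mu_1(\zeta)
\end{equation}
at all $z\in\Omega$ where $\int R(z,\zeta)|\mu_1(\zeta)|\,dm_1(\zeta)<\infty$. This condition
holds almost everywhere for the area, and also for $m$ by Lemma \ref{lem1}. The function
\eqref{defpsi} equals $e^\Phi\mu_1$ at $m$-almost every point, and
$\Delta\psi_1=v_1e^\Phi\mu_1$ in the sense of distributions. The right side belongs to
$H^{-1}$ by \eqref{dual}. Therefore $\psi_1\in H^1_{\rm loc}(\Omega)$.

It remains to check that the element of $L^2(m)$ defined by this $H^1$ function is given by
the pointwise formula \eqref{defpsi}. Mollify $\psi_1$ in a chart with a radial mollifier.
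The mollifications converge locally in $H^1$, and so they converge locally in $L^2(m)$ to
that element. The mollified kernels $G$ converge to $G$ for $\zeta\ne z$. They are bounded by
a fixed multiple of $R$, by \eqref{Rlog} and the superharmonicity of $-\log|z|$. Since $m_1$
has no atoms, dominated convergence shows that the mollifications also converge to
\eqref{defpsi} wherever the latter is defined. The two limits agree $m$-almost everywhere.

The proof for $\psi_2$ is the same, with the kernel
$e^{-\overline{\Phi(z)}}\,\overline{g_{-\Phi}(z,\zeta)}\,e^{\overline{\Phi(\zeta)}}$.
\end{proof}

\section{Optimality of Theorem \ref{theo1}}\label{secopt}

We now prove Theorem \ref{theo2}. A narrow attractive well, tuned just past resonance, acts
on its surroundings as a repulsive obstacle of fixed strength. Its $L^1$ norm can
nevertheless be as small as we wish. We surround $K$ by infinitely many such wells.

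Until the last proof, all functions are scalar and real. For a function $f$ on a disc we
write $f^\circ$ for its angular average about the centre, $f^\perp=f-f^\circ$, and $c(f)$ for
its mean over the boundary circle. Let $B_t=\{|x|<t\}$. We shall use the inequality
\begin{equation}\label{hardy}
\int_{B_1}\frac{|f^\perp|^2}{|x|^2}\,dx\le\int_{B_1}|\nabla f^\perp|^2dx,
\end{equation}
which is Wirtinger's inequality on each circle. We also use that $\nabla f^\circ$ and
$\nabla f^\perp$ are orthogonal in $L^2(B_1)$.\smallskip

Fix a radial function $0\le\omega\in C_c^\infty(B_1)$ with $\int\omega=2\pi$. For
$L\ge L_0:=2+2\sup\omega$, put $\delta=e^{-L}$,
$\omega_\delta(x)=\delta^{-2}\omega(x/\delta)$ and
\[
w_L(x)=1+\frac1{2\pi}\int\log\max(|x|,|y|)\,\omega_\delta(y)\,dy .
\]
This is $1$ plus the logarithmic potential of $\omega_\delta$, so $\Delta w_L=\omega_\delta$.
We have $w_L=1+\log|x|$ for $|x|\ge\delta$, and $1+\log|x|\le w_L\le1-L$ for $|x|\le\delta$.
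Moreover $|\nabla w_L|\le C/\max(|x|,\delta)$. Hence
\begin{equation}\label{wL}
\int_{B_1}|w_L-1|^2dx\le C,\qquad\int_{B_1}|\nabla w_L|^2dx\le CL .
\end{equation}
Define $q_L=\omega_\delta/w_L$ on $B_\delta$ and $q_L=0$ elsewhere. This is a smooth
function, and
\begin{equation}\label{qL}
-\Delta w_L+q_Lw_L=0,\qquad0\le-q_L\le\frac{\omega_\delta}{L-1}\le\frac1{2|x|^2}.
\end{equation}

Let $U=D\setminus K$ and $d(x)=\operatorname{dist}(x,K)$. Take a Whitney decomposition of
$\R^2\setminus K$, that is, a tiling by dyadic squares whose distance to $K$ lies between one
and four times their diameter \cite[Ch.~VI]{St}. Fix a small $d_0>0$ and keep the squares
which meet $\{d\le d_0\}$. Subdivide each of them, of side $t$ say, into squares of side
$t^2$. The resulting squares $Q$ cover $\{0<d\le d_0\}$ and lie in $\{0<d\le2d_0\}$. Their
sides $\ell_Q$ satisfy
\begin{equation}\label{sides}
d^2/50\le\ell_Q\le d^2/2\quad\text{on }Q .
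\end{equation}
Put
\[
L_Q=\exp\big(\ell_Q^{-1/4}\big),\qquad
e_Q(f)=\int_Q\left(|\nabla f|^2+\ell_Q^{-2}|f|^2\right)dx .
\]
We take $d_0$ so small that $\{d\le3d_0\}\subset D$ and $L_Q\ge L_0$ for all $Q$.

Let $x_Q$ be the centre of $Q$, let $\rho_Q=\ell_Q/4$, and let $B_Q$ be the disc with centre
$x_Q$ and radius $\rho_Q$. Write $c_Q(f)$ for the mean of $f$ over $\partial B_Q$. By the
trace theorem and scaling, $|c_Q(f)|^2\le Ce_Q(f)$. On $B_Q$ define
\[
v(x)=\rho_Q^{-2}\,q_{L_Q}\Big(\frac{x-x_Q}{\rho_Q}\Big),\qquad
w_Q(x)=w_{L_Q}\Big(\frac{x-x_Q}{\rho_Q}\Big).
\]
Set $v=0$ outside the discs $B_Q$, and $w_Q=1$ outside $B_Q$. The family of squares is
locally finite in $U$. So $v$ is smooth outside $\partial K$.

\begin{lem}\label{lem5}
We have $\int_D|v|\log^\alpha(2+|v|)\,dx<\infty$ for $0\le\alpha<1$, and $\beta(v)\le1$.
\end{lem}

\begin{proof}
By \eqref{qL}, $\int_Q|v|\,dx\le C/L_Q$, and $|v|\le C\ell_Q^{-2}e^{2L_Q}$ on $Q$. Thus
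$\log(2+|v|)\le CL_Q$ on $Q$, and the integral is at most
\[
C\sum_QL_Q^{\alpha-1}\le C_\alpha\sum_Q\ell_Q^2<\infty .
\]

On the unit disc, the Cauchy-Schwarz inequality along a radius gives
\[
|f^\circ(x)-c(f)|^2\le\frac1{2\pi}\log\frac1{|x|}\int_{B_1}|\nabla f^\circ|^2 .
\]
Also $\int\omega_\delta\log(1/|x|)\,dx=2\pi L+C$. Using \eqref{hardy} for $f^\perp$, we obtain
\[
\int_{B_1}\omega_\delta|f-c(f)|^2dx\le(L+C)\int_{B_1}|\nabla f|^2dx .
\]
Let $0<\varepsilon<1$. We combine this with \eqref{qL} and with
$|f|^2\le(1+\varepsilon)|f-c(f)|^2+(1+\varepsilon^{-1})|c(f)|^2$. After scaling, the result is
\[
\int_Q|v||f|^2dx\le(1+\varepsilon)\int_Q|\nabla f|^2dx+C_\varepsilon L_Q^{-1}e_Q(f).
\]
The numbers $L_Q^{-1}\ell_Q^{-2}$ are bounded. We have $C_\varepsilon L_Q^{-1}\le\varepsilon$
for all but finitely many $Q$, and $v$ is bounded on the exceptional squares. Summing over
$Q$ gives $\beta(v)\le1+2\varepsilon$.
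\end{proof}

We next turn \eqref{equa} on $U$ into a coercive problem. Define
\begin{align*}
Pf&=f+\sum_Qc_Q(f)(w_Q-1),\\
\cB(f,\phi)&=\int_U\nabla f\cdot\nabla\phi\,dx
+\sum_Q\left(2\pi c_Q(f)c_Q(\phi)+\int_{B_Q}vf^\perp\phi^\perp dx\right).
\end{align*}
Since $w_Q=1$ on $\partial B_Q$, we have $c_Q(Pf)=c_Q(f)$. So $P$ is a bijection of
$H^1_{\rm loc}(U)$, and its inverse is obtained by changing the sign of the sum.

By \eqref{hardy} and \eqref{qL}, the contribution $\cB_Q(f,f)$ of the square $Q$ to
$\cB(f,f)$ is at least $\frac12\int_Q|\nabla f|^2+2\pi c_Q(f)^2$. Poincar\'e's inequality and
scaling then give
\begin{equation}\label{coerc}
c_0\,e_Q(f)\le\cB_Q(f,f)\le C\,e_Q(f),
\end{equation}
with $c_0>0$ and $C$ independent of $Q$. We call $f\in H^1_{\rm loc}(U)$ a
\emph{$\cB$-solution} if $\cB(f,\phi)=0$ for every $\phi\in H^1(U)$ with compact support
in $U$.

\begin{lem}\label{lem6}
Let $f\in H^1_{\rm loc}(U)$. Then $u=Pf$ solves $-\Delta u+vu=0$ in $U$ if and only if $f$ is
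a $\cB$-solution.
\end{lem}

\begin{proof}
In either case $f^\circ$ is constant on each $B_Q$. Indeed, if $u$ is a solution, then
$u^\circ$ is a regular radial solution on $B_Q$. So $u^\circ=c_Q(u)w_Q$, which means that
$f^\circ=c_Q(f)$. If $f$ is a $\cB$-solution, radial test functions supported in $B_Q$ show
that $f^\circ$ is harmonic, hence constant.

For such $f$ we have $u=f^\perp+c_Q(f)w_Q$ and $\nabla u=\nabla f+c_Q(f)\nabla w_Q$ on $B_Q$.
The normal derivative of $w_Q$ on $\partial B_Q$ is $1/\rho_Q$. By \eqref{qL} and Green's
formula,
\[
\int_{B_Q}\left(\nabla w_Q\cdot\nabla\phi+vw_Q\phi\right)dx=2\pi c_Q(\phi).
\]
Also $\int_{B_Q}vf^\perp\phi=\int_{B_Q}vf^\perp\phi^\perp$, since $v$ is radial on $B_Q$.
Therefore $\int_U(\nabla u\cdot\nabla\phi+vu\phi)\,dx=\cB(f,\phi)$ for every test function
$\phi$.
\end{proof}

\begin{lem}\label{lem7}
If $f$ is a $\cB$-solution and $f\in L^2(U)$, then $\sum_Qe_Q(f)<\infty$, and $u=Pf$ satisfies
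\begin{equation}\label{decay}
\int_{0<d<d_0}\left(d^{-2}|\nabla u|^2+d^{-4}|u|^2\right)dx<\infty .
\end{equation}
\end{lem}

\begin{proof}
We need weights which are constant on each $B_Q$. Let $\Theta$ be the map which equals
\[
\Theta(x)=x_Q+2\,(|x-x_Q|-\rho_Q)_+\,\frac{x-x_Q}{|x-x_Q|}
\qquad\text{for }|x-x_Q|\le2\rho_Q,
\]
and which is the identity elsewhere. It maps each $Q$ to itself and collapses $B_Q$ to a
point. So $\tilde d=d\circ\Theta$ is constant on each $B_Q$ and satisfies \eqref{sides} in
place of $d$. Moreover $|\nabla\tilde d|\le2$.

Put $\gamma=(c_0/2)^{1/2}$ and $d_1=\min(d_0,\gamma)/2$. For $0<2\varepsilon<s<d_1$ let $h$ be
the continuous function with
\[
h(t)=e^{\gamma/s}(t/s)^2\ \text{ on }[2\varepsilon,s],\qquad
h(t)=e^{\gamma/t}\ \text{ on }[s,d_1],
\]
which is linear on $[\varepsilon,2\varepsilon]$ and on $[d_1,2d_1]$ and vanishes outside
$[\varepsilon,2d_1]$. Let $\phi=h(\tilde d)$. Its support is compact in $U$ and is covered by
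the squares.

On $[2\varepsilon,d_1]$ we have $|h'(t)|\le\gamma h(t)/t^2$. Hence, by \eqref{sides},
\[
|\nabla\phi|\le\gamma\,\phi/\ell_Q\quad\text{on }Q\cap\{2\varepsilon\le\tilde d\le d_1\}.
\]
On $\{\tilde d<2\varepsilon\}$ we have $|\nabla\phi|\le C_s\varepsilon$. On
$\{\tilde d>d_1\}$ we have $|\nabla\phi|\le C$, with $C$ independent of $s$ and $\varepsilon$.

As $\phi$ is constant on each $B_Q$, the equation $\cB(f,\phi^2f)=0$ reads
\[
\cB(\phi f,\phi f)=\int_U|\nabla\phi|^2f^2\,dx .
\]
We use \eqref{coerc} on the left and absorb the middle region on the right. This gives
\[
\frac{c_0}2\sum_Qe_Q(\phi f)\le\left(C_s^2\varepsilon^2+C^2\right)\|f\|^2_{L^2(U)} .
\]
If $s\le\tilde d\le d_1$ on $Q$, then $|\nabla\phi|\le\gamma\phi/\ell_Q$ and
$\phi^2\ge\exp\big(\gamma\ell_Q^{-1/2}/4\big)$ on $Q$. For such squares it follows that
\[
\exp\big(\gamma\ell_Q^{-1/2}/4\big)\,e_Q(f)\le Ce_Q(\phi f).
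\]
Only finitely many squares meet $\{\tilde d>d_1\}$. Letting $\varepsilon\to0$ and then
$s\to0$, we obtain
\[
\sum_Q\exp\big(\gamma\ell_Q^{-1/2}/4\big)\,e_Q(f)<\infty .
\]
By \eqref{wL}, $e_Q(u)\le CL_Qe_Q(f)$. Since $L_Q=\exp(\ell_Q^{-1/4})$, we conclude that
$\sum_Q\ell_Q^{-1}e_Q(u)<\infty$. Together with \eqref{sides}, this implies \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
On $U$ the potential $vI+v_0$ is real and scalar. So the preceding lemmata apply to the real
and imaginary parts of each component of a solution.

Let $\cH$ be the Hilbert space of functions $f\in H^1(U)$ with $\sum_Qe_Q(f)<\infty$. Let
$\cH_0$ be the subspace of those which vanish on $\partial D$. By \eqref{coerc} and
Poincar\'e's inequality, $\cB$ is bounded on $\cH$ and coercive on $\cH_0$.

Put $\chi_\varepsilon=1-\theta(d/\varepsilon)$, with $\theta$ as in section \ref{secprel}.
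This function vanishes near $K$ and equals $1$ for $d\ge\varepsilon$, and
$|\nabla\chi_\varepsilon|\le C/d$. For $f\in\cH$ we have $\chi_\varepsilon f\to f$ in $\cH$.
Hence the functions with compact support in $U$ are dense in $\cH_0$. By the Lax-Milgram
theorem, each element of $H^{1/2}(\partial D)$ is the boundary value of exactly one
$\cB$-solution $f\in\cH$.

\emph{Existence.} For this $f$, put $u=Pf$ on $U$ and $u=0$ on $K$. Note that $u=f$ near
$\partial D$. By \eqref{decay}, the functions $\chi_\varepsilon u$ converge to $u$ in
$H^1(D)$, so $u\in H^1(D)$. Lemma \ref{lem5} then gives $vu\in L^1(D)$. Let
$\phi\in C_c^\infty(D)$. By Lemma \ref{lem6},
\[
\int_D\chi_\varepsilon\left(\nabla u\cdot\nabla\phi+vu\phi\right)dx
=-\int_D\phi\,\nabla u\cdot\nabla\chi_\varepsilon\,dx .
\]
The right side is at most $C\int_{0<d<\varepsilon}d^{-1}|\nabla u|\,dx$ in absolute value,
and this tends to zero by \eqref{decay}. So $-\Delta u+vu=0$ on all of $D$. Doing this for
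each component, we obtain a function $\psi$ with any prescribed boundary value. It vanishes
on $K$, so $v_0\psi=0$, and $\psi$ solves \eqref{equa} with the potential $vI+v_0$. Neither
$\psi$ nor $\cE_{vI+v_0}(\psi,\cdot)$ depends on $v_0$.

\emph{Uniqueness.} Let $\psi\in H^1_0(D,\C^n)$ be a solution, and let $u$ be the real or
imaginary part of one of its components. By Lemma \ref{lem6}, $f=P^{-1}(u|_U)$ is a
$\cB$-solution. The first inequality in \eqref{wL} gives
\[
\int_Qf^2dx\le2\int_Qu^2dx+C\ell_Q^2\,c_Q(u)^2\le C\|u\|^2_{H^1(Q)},
\]
so $f\in L^2(U)$. By Lemma \ref{lem7}, $f\in\cH_0$, and thus $f=0$. Hence $\psi$ is supported
in $K$, where $v=0$. It is therefore a compactly supported solution of $\Delta\psi=v_0\psi$,
and it belongs to $H^2$. The standard Carleman estimate
$\lambda\|e^{\lambda x_1}\psi\|_{L^2}\le C\|e^{\lambda x_1}\Delta\psi\|_{L^2}$, for
$\psi\in H^2$ supported in $K$ and large $\lambda$, shows that $\psi=0$.

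We have proved ii) and iii). Lemma \ref{lem5} gives i), except for the inequality
$\beta(v)\ge1$. Since $v_0$ is bounded, $\beta(vI+v_0)=\beta(v)$. If this number were less
than $1$, then iii) would contradict Theorem \ref{theo1}.
\end{proof}

\end{document}
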